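\documentclass[11pt]{article}

\usepackage[a4paper,margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{microtype}
\usepackage{cite}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\dhat}{\widehat d}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\setlist[enumerate,1]{label=\textup{(\roman*)},leftmargin=2.1em,itemsep=3pt}
\title{\bfseries Cluster counting and bi-Lipschitz embeddings of one-dimensional metric spaces}
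\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that every David--Semmes regular map from a metric space into the real line is a coordinate of a bi-Lipschitz embedding into $\R^3$. This settles the remaining case of Question~8 of Heinonen and Semmes, whose answer is known to be negative for all targets of higher dimension. We also prove that every Ahlfors $1$-regular metric space admits a bi-Lipschitz embedding into $\R^3$, with distortion controlled by the regularity constant. The dimension three is optimal in both theorems. A count of inverse image clusters, or of disjoint balls, limits the scales at which a Lipschitz function can collapse distances, and weighted length metrics turn this count into an embedding. Finite graphs with loops at staggered scales show that a linear bound on covering numbers alone is insufficient.
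\end{abstract}

\section{Introduction}\label{sec1}

\subsection{The embedding problem}
The eighth of the thirty-three questions of Heinonen and Semmes~\cite{HS} compares two ways of mapping a metric space into a Euclidean space. A Lipschitz map is \emph{regular}, in the sense of David and Semmes~\cite{DS}, if there is a constant $C$ such that the inverse image of every ball of radius $r$ can be covered by $C$ balls of radius $Cr$. Bi-Lipschitz embeddings are regular, and so are maps that fold a space a bounded number of times.

\begin{question}\label{que:HS}
Let $k\ge1$, and suppose that an Ahlfors regular metric space admits a regular map into $\R^k$. Does it admit a bi-Lipschitz embedding into some Euclidean space?
\end{question}

David and Eriksson-Bique~\cite{DE} showed that the answer is negative for $k\ge2$: the slit carpet has a regular map into the plane, but no bi-Lipschitz embedding into a uniformly convex Banach space. See~\cite{EJ} for subsequent quantitative work on slit carpets. The case $k=1$ is recorded as open in the survey of David, Pankka and Tyson~\cite[Section~3]{DPT}. We answer it affirmatively in two ways. The first uses only the map, and the second uses only the Ahlfors regularity and the resulting bound on the dimension.

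\subsection{Regular maps into the line}
For an integer $m\ge1$, call $f\colon X\to\R$ \emph{$m$-regular} if it is $1$-Lipschitz and the inverse image of every interval of length $t>0$ is covered by at most $m$ sets of diameter at most $mt$. We refer to these sets as \emph{clusters} over the interval. Every regular map into $\R$ has a positive multiple that is $m$-regular for some $m$.

\begin{theorem}\label{thm:regular}
Let $X$ be a metric space and let $f\colon X\to\R$ be $m$-regular. There is a map $g\colon X\to\R^2$ such that
\[
 (f,g)\colon X\longrightarrow\R^3
\]
is a bi-Lipschitz embedding with distortion bounded in terms of $m$ alone.
\end{theorem}

\begin{corollary}\label{cor:HS}
The answer to Question~\ref{que:HS} is positive for $k=1$. In view of~\cite{DE}, it is positive for no other $k$.
\end{corollary}

Where $f$ nearly identifies two distant points, we separate them by adding a bump function around one of the two. A point may lie under such bumps at infinitely many scales, so the main task is to keep their sum Lipschitz. We place the bump on the sheet which, over most nearby values, disappears first as the target interval shrinks. The other sheet then survives as a cluster over the smaller intervals, and there is room for only $m$ clusters. Along an almost geodesic chain, the average number of scales that need a bump is therefore bounded. A weighted length metric then moves the slope of each bump to places where few smaller bumps occur.

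\subsection{Ahlfors regular spaces of dimension one}
A metric space $(X,d)$ satisfies the \emph{packing condition} with constant $\Lambda\ge1$ if
\begin{equation}\label{eq:packing}
 \sum_i r_i\le\Lambda R
\end{equation}
whenever finitely many points $x_i$ lie in a ball of radius $R$, the numbers $r_i$ lie in $(0,R]$, and $d(x_i,x_j)\ge\max\{r_i,r_j\}$ for $i\ne j$.

\begin{theorem}\label{thm:packing}
Every metric space satisfying the packing condition admits a bi-Lipschitz embedding into $\R^3$ with distortion bounded in terms of $\Lambda$ alone.
\end{theorem}

\begin{corollary}\label{cor:ahlfors}
Every Ahlfors $Q$-regular metric space with $0<Q\le1$ admits a bi-Lipschitz embedding into $\R^3$ with distortion bounded in terms of its regularity constant alone.
\end{corollary}

No connectedness, rectifiability or completeness is assumed. The significant case is $Q=1$. For $Q<1$ the space is bi-Lipschitz equivalent to an ultrametric space~\cite[Chapter~15]{DS}, and an embedding into some Euclidean space follows from Assouad's theorem~\cite{As}. For every $Q>1$, Laakso's Ahlfors $Q$-regular spaces embed into no Euclidean space~\cite{CK,La1}. Thus the range of $Q$ is optimal.

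The target is optimal as well. The complete graph on five vertices, with edges of unit length, is Ahlfors $1$-regular, and the distance from a vertex is a regular map into $\R$. This graph has no topological embedding into the plane.

\subsection{Covering bounds and their insufficiency}
The hypothesis of either theorem implies a \emph{linear covering bound}: for some $\Lambda\ge1$,
\begin{equation}\label{eq:covering}
 \#Z\le\Lambda R/s\quad\text{for every $s$-separated set }Z\subset B(x,R),\qquad 0<s\le R.
\end{equation}
This is the packing condition for equal radii. It does not suffice, even for embeddings into Hilbert space.

\begin{theorem}\label{thm:example}
There are finite metric spaces $X_n$, $n\ge0$, satisfying~\eqref{eq:covering} with one constant $\Lambda$, such that every embedding of $X_n$ into a Hilbert space has distortion at least $\sqrt{1+n/2}$.
\end{theorem}

\subsection{Relation to earlier work}
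Our count of clusters parallels the cluster argument of Zhong~\cite[Lemma~4.4 and Theorem~6.1]{Zh}. For a branched cover of degree $m$ with bounded length distortion, the inverse image of a small ball has at most $m$ components, each of diameter controlled by the radius. A fiber with two distant points forces the number of components to increase over a smaller ball, and this can happen only $m-1$ times. Zhong deduces porosity of branch values. That count relies on openness, which guarantees that no cluster disappears as the ball shrinks. Section~\ref{sec5} gives a similar count for maps that are not open. Both~\cite{Zh} and the present paper use a reduction to one property of a metric defined by minimizing a cost over paths. The homological arguments of that paper are not needed here.

The closest positive result on Question~\ref{que:HS} is due to Guo and Williams~\cite{GW}, who developed the pullback metric used in~\cite{Zh}. They embed $X$ into $Y\times\R^N$ when there is an open discrete map $X\to Y$ of bounded multiplicity and bounded diameter distortion, both spaces have bounded turning, and $Y$ is doubling. Theorem~\ref{thm:regular} requires neither openness nor bounded turning. Among one-dimensional spaces, Euclidean embeddings were known for doubling geodesic trees~\cite{GKL} and, more generally, for doubling trees of bounded turning~\cite{DEV}. The spaces in Corollary~\ref{cor:ahlfors} may contain loops and gaps at arbitrarily many scales.

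Several of our tools have well-known antecedents. Sums of bump functions over nets go back to Assouad~\cite{As}, and Naor and Neiman~\cite{NN} used the local lemma scale by scale to reduce the dimension in his theorem. The exponential weights in Section~\ref{sec3} are modeled on Jones's construction of bounded solutions of the $\overline\partial$-equation~\cite{J1}. Modified path lengths are used to produce Lipschitz functions of small local slope in~\cite{AGPP,Ba}. Paying for a lack of straightness with a gain in length is the principle of the traveling salesman theorem~\cite{J2}; see~\cite{Sc} for metric spaces. The six-edge graph and the stretching argument in Section~\ref{sec7} are those of Laakso~\cite{La2} and Lang and Plaut~\cite{LP}. Our contribution there is the choice of scales that gives~\eqref{eq:covering}.

\subsection{Organization}
Section~\ref{sec2} contains notation and the reduction to finite spaces. Section~\ref{sec3} constructs the weighted length metrics, and Section~\ref{sec4} derives a criterion for embedding into $\R^3$. We verify the criterion for regular maps in Section~\ref{sec5} and under the packing condition in Section~\ref{sec6}. Theorem~\ref{thm:example} is proved in Section~\ref{sec7}. Section~\ref{sec8} lists two questions.

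\section{Preliminaries and reduction to finite spaces}\label{sec2}

\subsection{Notation}
Balls are closed, and the distance to the empty set is infinite. A set is \emph{$s$-separated} if distinct points of it have distance at least $s$. The \emph{distortion} of an embedding is the product of its Lipschitz constant and that of its inverse. We write $\DD=\{2^j:j\in\Z\}$. A space is \emph{Ahlfors $Q$-regular} with constant $C_A\ge1$ if it carries a Borel measure $\mu$ with
\[
 C_A^{-1}r^Q\le\mu(B(x,r))\le C_Ar^Q
\]
for all $x$ and all finite $r$ with $0<r\le\diam X$. The upper bound then holds for all $r>0$.

A \emph{chain} is a finite sequence $(x_0,\dots,x_n)$, $n\ge1$, in which consecutive points are distinct. Its \emph{edges} are the pairs $e=(x_i,x_{i+1})$. We put $|e|=d(x_i,x_{i+1})$, and the \emph{length} of the chain is $\sum_e|e|$.

\subsection{Packing and covering}
\begin{lemma}\label{lem:hyp}
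\begin{enumerate}
\item An Ahlfors $Q$-regular space with $0<Q\le1$ satisfies the packing condition with $\Lambda=6C_A^2$.
\item The packing condition implies~\eqref{eq:covering} with the same constant.
\item A space with an $m$-regular map into $\R$ satisfies~\eqref{eq:covering} with $\Lambda=5m^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) We may assume that there are at least two points $x_i$, so that $r_i\le\diam X$. The balls $B(x_i,r_i/3)$ are disjoint and lie in a ball of radius $2R$. Comparing measures gives $\sum r_i/R\le\sum(r_i/R)^Q\le6^QC_A^2$.

(ii) Take all $r_i$ equal to $s$.

(iii) Cover $f(B(x,R))$ by at most $5mR/s$ intervals of length $s/(2m)$. A cluster over one of them has diameter at most $s/2$, so it contains at most one point of $Z$.
\end{proof}

\subsection{Finite subsets}
The packing condition and $m$-regularity pass to subsets. The following lemma therefore reduces both embedding theorems to finite spaces.

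\begin{lemma}\label{lem:finite}
Suppose that, for a fixed $K$, every finite subset of $X$ has a map $F$ into $\R^3$ with
\begin{equation}\label{eq:bilip}
 K^{-1}d(x,y)\le|F(x)-F(y)|\le2d(x,y).
\end{equation}
Then $X$ has such a map. If the first coordinates of the given maps are restrictions of one function $f$, then the first coordinate on $X$ can be taken to be $f$.
\end{lemma}
\begin{proof}
Fix $x_0\in X$. Put $y_0=0$ for the first assertion and $y_0=(f(x_0),0,0)$ for the second. In the compact product $\prod_{x\in X}B(y_0,2d(x,x_0))$, the required conditions on a finite set containing $x_0$ define a closed subset. It is nonempty, as one sees by translating the given map. These closed sets have the finite intersection property.
\end{proof}

\subsection{The local lemma}
Consider finitely many events, each determined by a specified subset of a finite family of independent random variables. Two events are \emph{neighbors} if they are the same event or their subsets intersect.

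\begin{lemma}\label{lem:LLL}
If, for every event, the probabilities of its neighbors have sum at most $1/4$, then with positive probability none of the events occurs.
\end{lemma}
\begin{proof}
The Lov\'asz local lemma~\cite[Lemma~5.1.1]{AS} gives the conclusion if there are $\xi_i\in[0,1)$ such that the probability $P_i$ of the $i$th event is at most $\xi_i\prod_j(1-\xi_j)$, where $j$ runs over its other neighbors. Take $\xi_i=2P_i$. The product is then at least $1-\sum_j\xi_j\ge1/2$.
\end{proof}

\section{Sparse markings and weighted length metrics}\label{sec3}

In this section and the next, $(X,d)$ is finite and $f\colon X\to\R$ is $1$-Lipschitz.

\subsection{Straight chains and windows}
Fix $0<\varepsilon\le1$ and $L\ge1$. For a chain $\sigma=(p_0,\dots,p_k)$ of length $\ell$, the \emph{parameter} $t_i\in[0,\ell]$ of $p_i$ is the sum of the lengths of the preceding edges. The edge $(p_i,p_{i+1})$ has \emph{parameter interval} $[t_i,t_{i+1}]$.

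\begin{definition}\label{def:straight}
The chain $\sigma$ is \emph{straight}, with \emph{slope} $\lambda\in\R$, if for all $i<j$
\begin{equation}\label{eq:straight}
 d(p_i,p_j)\ge\tfrac12(t_j-t_i),\qquad
 |f(p_j)-f(p_i)-\lambda(t_j-t_i)|\le\varepsilon(t_j-t_i).
\end{equation}
A \emph{window} of scale $r\in\DD$ with center $p_i$ is an interval $J=[t_i-Lr,t_i+Lr]\subset[0,\ell]$ such that every edge whose parameter interval meets $J$ has length at most $\varepsilon r$. A family of windows is \emph{separated} if any two of its members of equal scale are disjoint.
\end{definition}

\begin{definition}\label{def:sparse}
A \emph{marking} is a family of sets $E_r\subset X$, $r\in\DD$, all but finitely many of them empty. A window of scale $r$ with center $p$ is \emph{marked} if $\dist(p,E_r)\le4r$. The marking is \emph{sparse}, with data $(\varepsilon,L,A)$, if on every straight chain of length $\ell$ the scales of every separated family of marked windows have sum at most $A\ell$.
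\end{definition}

Fix a sparse marking for the rest of the section. We first restate sparseness as a bound on an average over edges.

\begin{lemma}\label{lem:average}
Let $(p_0,\dots,p_k)$ be a straight chain of length $\ell$, and put
\[
 n_i=\#\{r\in\DD: d(p_i,p_{i+1})\le r\le\ell,\ \dist(p_i,E_r)\le4r\}.
\]
Then $\sum_i n_i\,d(p_i,p_{i+1})\le A'\ell$, where $A'=L(24/\varepsilon+5A)$.
\end{lemma}
\begin{proof}
Let $I_r$ be the set of indices $i$ for which $r$ is counted in $n_i$. The edges with $i\in I_r$ and $t_i$ in a given interval of length $T$ have total length at most $T+r$.

Suppose that $i\in I_r$ and $p_i$ is not the center of a window of scale $r$. Then $t_i$ is within $Lr$ of $0$, of $\ell$, or of an endpoint of the parameter interval of an edge $e$ with $|e|>\varepsilon r$. Each of these exceptional points accounts for length at most $3Lr$. The total contribution of all such pairs $(i,r)$ is at most
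\[
 \sum_{r\le\ell}6Lr+\sum_e\sum_{r<|e|/\varepsilon}6Lr\le24L\ell/\varepsilon.
\]
The remaining indices in $I_r$ are centers of marked windows. Choose a maximal disjoint family among these windows. Every remaining $t_i$ is within $2Lr$ of the midpoint of a chosen window, so each chosen window accounts for length at most $5Lr$. By sparseness, the sum over all scales is at most $5LA\ell$.
\end{proof}

\subsection{Extracting a straight chain}
We use the auxiliary metric
\[
 \dhat(x,y)=\sqrt{d(x,y)^2+(f(x)-f(y))^2},\qquad d\le\dhat\le\sqrt2\,d,
\]
and put $\zeta=\varepsilon^2/8$.

\begin{lemma}\label{lem:aligned}
For distinct $x,x'\in X$ there is a function $h\colon X\to\R$, $1$-Lipschitz for $\dhat$, such that $h(x')-h(x)=\dhat(x,x')$ and such that a chain is straight whenever all its edges $(p,q)$ satisfy
\begin{equation}\label{eq:aligned}
 h(q)-h(p)\ge(1-\zeta)\,\dhat(p,q).
\end{equation}
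\end{lemma}
\begin{proof}
Let $(\alpha,\beta)=(d(x,x'),f(x')-f(x))/\dhat(x,x')$. This is a unit vector with $\alpha\ge1/\sqrt2$. Put $h=\alpha\,d(x,\cdot)+\beta f$. For a pair $(p,q)$ write $t=d(p,q)$ and $\Delta=f(q)-f(p)$. Then
\[
 h(q)-h(p)\le\alpha t+\beta\Delta\le\dhat(p,q),
\]
with equality throughout for $(x,x')$. If~\eqref{eq:aligned} holds, each of these two inequalities loses at most $\zeta\dhat(p,q)$. The first therefore gives
\[
 d(x,q)-d(x,p)\ge(1-2\zeta)t\ge t/2.
\]
The second gives
\[
 (\alpha\Delta-\beta t)^2=\dhat(p,q)^2-(\alpha t+\beta\Delta)^2\le2\zeta\,\dhat(p,q)^2\le4\zeta t^2,
\]
so $|\Delta-\lambda t|\le\sqrt{8\zeta}\,t=\varepsilon t$ for $\lambda=\beta/\alpha$. Summing these two estimates over consecutive edges proves~\eqref{eq:straight}.
\end{proof}

\subsection{The weighted length metric}
Set
\begin{equation}\label{eq:constants}
 c=\frac1{48},\qquad\eta=\frac{\zeta}{12(A'+4)}.
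\end{equation}
For $\rho>0$ and an edge $e=(u,v)$ define
\[
 \begin{aligned}
 N_\rho(e)&=\#\{r\in\DD:|e|\le r\le\rho,\ \dist(\{u,v\},E_r)\le2r\},\\
 w_\rho(e)&=|e|\exp(-\eta N_\rho(e)).
 \end{aligned}
\]
For a chain $\gamma$ let $w_\rho(\gamma)$ be the sum over its edges. Put $D_\rho(u,u)=0$ and, for $u\ne v$,
\[
 D_\rho(u,v)=\inf\{w_\rho(\gamma):\gamma\text{ a chain from }u\text{ to }v\}.
\]
This is a metric on $X$, and $D_\rho(u,v)\le w_\rho(u,v)\le d(u,v)$. An edge becomes cheaper with each marked scale above it. The next proposition shows that these discounts cannot collapse distances of size $\rho$.

\begin{proposition}\label{prop:weighted}
If $d(u,v)\ge\rho$, then $D_\rho(u,v)\ge c\rho$.
\end{proposition}
\begin{proof}
We prove by induction on $n$ that, for every $\rho>0$,
\begin{equation}\label{eq:induction}
 w_\rho(\gamma)\ge c\rho\quad\text{for all chains }\gamma=(x_0,\dots,x_n)\text{ with }\dhat(x_0,x_n)\ge\rho.
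\end{equation}
First observe that
\begin{equation}\label{eq:long}
 w_\rho(u,v)\ge2c\rho\quad\text{whenever }\dhat(u,v)\ge\rho/8.
\end{equation}
Indeed, $d(u,v)\ge\rho/12$, so $N_\rho(u,v)\le4$, and $\exp(-4\eta)\ge1/2$. This settles $n=1$.

Let $n\ge2$, and take $h$ from Lemma~\ref{lem:aligned} for the pair $(x_0,x_n)$. Among the subsequences of $\gamma$ that retain the first and last terms and form a chain whose edges satisfy~\eqref{eq:aligned}, choose one with the most terms. Call it $\sigma=(p_0,\dots,p_k)$. It exists because $(x_0,x_n)$ qualifies. It is straight, and its length $\ell$ is at least $\rho/\sqrt2$. Let $n_i$ be as in Lemma~\ref{lem:average}, put $\rho_i=\dhat(p_i,p_{i+1})$, and let $\gamma_i$ be the part of $\gamma$ from $p_i$ to $p_{i+1}$.

Suppose that an edge $e$ has an endpoint within distance $2\rho_i$ of $p_i$, and that $\rho'\ge\rho_i/4$. We claim that
\begin{equation}\label{eq:compare}
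 N_\rho(e)\le N_{\rho'}(e)+n_i+4.
\end{equation}
A scale $r$ counted by $N_\rho(e)$ but not by $N_{\rho'}(e)$ lies in $(\rho_i/4,\rho]$. At most three such scales are smaller than $2\rho_i$, and at most one exceeds $\ell$. Each of the others satisfies $d(p_i,p_{i+1})\le r\le\ell$ and
\[
 \dist(p_i,E_r)\le2\rho_i+|e|+2r\le4r,
\]
so it is counted in $n_i$. This proves~\eqref{eq:compare}.

We next find, for each $i$, a number $\Theta_i\in(0,2\rho_i]$ with
\begin{equation}\label{eq:gain}
 w_\rho(\gamma_i)\ge c\,\Theta_i\exp(-\eta(n_i+4)),\qquad
 \Theta_i\ge h(p_{i+1})-h(p_i)+\zeta\rho_i/4.
\end{equation}
Let $y$ be the first vertex of $\gamma_i$ with $\dhat(p_i,y)\ge\rho_i/4$, and let $y^-$ be its predecessor.

\emph{Case 1: $\dhat(y^-,y)\ge\rho_i/8$.} Take $\Theta_i=2\rho_i$. The first inequality in~\eqref{eq:gain} follows by applying~\eqref{eq:long} at scale $\rho_i$ and~\eqref{eq:compare} with $\rho'=\rho_i$ to the edge $(y^-,y)$. The second holds because $h(p_{i+1})-h(p_i)\le\rho_i$.

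\emph{Case 2: $\dhat(y^-,y)<\rho_i/8$.} Then
\[
 \rho':=\dhat(p_i,y)\in[\rho_i/4,3\rho_i/8],\qquad
 \rho'':=\dhat(y,p_{i+1})\in[5\rho_i/8,11\rho_i/8].
\]
In particular $y$ is an interior vertex of $\gamma_i$. Take $\Theta_i=\rho'+\rho''$. By maximality of $\sigma$, one of the pairs $(p_i,y)$ and $(y,p_{i+1})$ violates~\eqref{eq:aligned}. Since $h$ is $1$-Lipschitz for $\dhat$, this gives the second inequality in~\eqref{eq:gain}. For the first, consider the part of $\gamma_i$ from $p_i$ to $y$, and the part from $y$ to the first later vertex at $\dhat$-distance at least $\rho''$ from $y$. Each has fewer than $n$ edges, so~\eqref{eq:induction} applies with $\rho'$ and $\rho''$, respectively. All their edges start within distance $\rho'+\rho''\le2\rho_i$ of $p_i$. Hence~\eqref{eq:compare} converts the two bounds into the first inequality in~\eqref{eq:gain}.

Finally we sum~\eqref{eq:gain}. Use $\exp(-t)\ge1-t$, the bounds $\rho_i\ge d(p_i,p_{i+1})$ and $\Theta_i\le3d(p_i,p_{i+1})$, and Lemma~\ref{lem:average}. The result is
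\[
 c^{-1}w_\rho(\gamma)\ge\sum_i\Theta_i-\eta\sum_i(n_i+4)\Theta_i
 \ge\dhat(x_0,x_n)+\frac{\zeta\ell}4-3\eta(A'+4)\ell.
\]
The last two terms cancel by~\eqref{eq:constants}, which proves~\eqref{eq:induction}.
\end{proof}

\section{A criterion for embedding into three dimensions}\label{sec4}

\begin{definition}\label{def:detect}
Let $0<\kappa\le1$ and $M\ge3$. A pair $x,y\in X$ is \emph{collapsed} if $|f(x)-f(y)|<\kappa\,d(x,y)$. Its \emph{scale} is the number $r\in\DD$ with $Mr\le d(x,y)<2Mr$. A marking \emph{detects collapse}, with data $(\kappa,M)$, if every collapsed pair of scale $r$ has a point in $E_r$.
\end{definition}

\begin{theorem}\label{thm:criterion}
Let $X$ be finite and satisfy~\eqref{eq:covering}, and let $f\colon X\to\R$ be $1$-Lipschitz. Suppose that some sparse marking detects collapse. Then there is $F\colon X\to\R^3$ satisfying~\eqref{eq:bilip}, with $K$ depending only on $\Lambda,\varepsilon,L,A,\kappa,M$. If $f$ is $m$-regular, the first coordinate of $F$ can be taken to be $f$, with $K$ depending also on $m$.
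\end{theorem}

\subsection{Bump functions with summable slopes}
Let $b\ge2$ be a power of two, to be chosen later. For $s\in b^{\Z}=\{b^j:j\in\Z\}$ choose a maximal $s$-separated subset $Z_s$ of
\[
 \bigcup\{E_r:r\in\DD,\ s\le r\le b^3s\}.
\]
Only finitely many $Z_s$ are nonempty. For $z\in Z_s$ define
\[
 \varphi_{z,s}(u)=\max\Bigl\{0,\ cs-\min_{u'\in B(z,s)}D_s(u,u')\Bigr\},
\]
where the ball is taken in the metric $d$. This function is $1$-Lipschitz for $D_s$, and hence for $d$. It takes values in $[0,cs]$ and equals $cs$ on $B(z,s)$. By Proposition~\ref{prop:weighted}, it vanishes wherever $d(u,z)\ge2s$. By~\eqref{eq:covering}, at most $2\Lambda$ of the functions of a given scale are nonzero at a given point.

\begin{lemma}\label{lem:sum}
Put $C_1=8\Lambda+16\Lambda/(1-\exp(-\eta))$, which does not depend on $b$. For all $u,v\in X$,
\[
 \sum_{s\in b^{\Z}}\sum_{z\in Z_s}|\varphi_{z,s}(u)-\varphi_{z,s}(v)|\le C_1\,d(u,v).
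\]
\end{lemma}
\begin{proof}
Let $u\ne v$. At each scale at most $4\Lambda$ terms are nonzero. The scales $s<d(u,v)$ therefore contribute at most $8\Lambda\,d(u,v)$.

List as $s_0<s_1<\cdots$ the scales $s\ge d(u,v)$ that contribute. For each $j$ there is $r_j\in\DD\cap[s_j,b^3s_j]$ with $\dist(\{u,v\},E_{r_j})\le2s_j\le2r_j$. Since $r_j<s_{j+4}$, the numbers $r_0,r_4,r_8,\dots$ are distinct, and $N_{s_i}(u,v)\ge\lfloor i/4\rfloor$. Each term of scale $s_i$ is thus at most
\[
 w_{s_i}(u,v)\le d(u,v)\exp(-\eta\lfloor i/4\rfloor).
\]
Summation over $i$ completes the proof.
\end{proof}

\subsection{Choice of coefficients}
\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Put $a=\kappa/(2C_1)$. We look for a map of the form
\[
 F=(f,0,0)+\sum_{s}\sum_{z\in Z_s}\varphi_{z,s}\,\omega_{z,s},\qquad \omega_{z,s}\in\R^3,\quad|\omega_{z,s}|\le a.
\]
By Lemma~\ref{lem:sum}, every such map is $2$-Lipschitz and satisfies $|F(x)-F(y)|\ge\kappa\,d(x,y)/2$ for all pairs that are not collapsed. It remains to separate the collapsed pairs.

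For $s\in\{b^{4j}:j\in\Z\}$, the \emph{block} $s$ consists of the coefficients of scales $s$ and $s/b$. Coefficients that belong to no block are set to zero. Block $s$ will separate the collapsed pairs whose scale satisfies
\begin{equation}\label{eq:range}
 s/b\le r<b^3s.
\end{equation}
These ranges partition $\DD$. We choose the finitely many nonempty blocks in decreasing order of $s$.

Fix a block $s$, suppose that all larger blocks have been chosen, and put $\delta=b^{-4}s$. Let $G$ be the sum defining $F$ with all smaller blocks omitted. Those blocks involve only scales at most $\delta$. However they are chosen later, we will have
\begin{equation}\label{eq:tail}
 |F-G|\le4\Lambda a\delta\le\delta.
\end{equation}
Choose the coefficients of block $s$ independently and uniformly in the ball of radius $a$ about the origin in $\R^3$.

Let $Y$ be a maximal $\delta$-separated subset of $X$, and fix $\pi\colon X\to Y$ with $d(x,\pi(x))\le\delta$. Order each collapsed pair $(x,y)$ satisfying~\eqref{eq:range} so that $x\in E_r$. Call its image $(u,v)=(\pi(x),\pi(y))$ \emph{near} if $r<s$ and \emph{far} if $r\ge s$. To each near pair and each far pair in $Y\times Y$ associate the event
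\begin{equation}\label{eq:event}
 |G(u)-G(v)|\le7\delta.
\end{equation}
An ordered pair in $Y\times Y$ thus carries at most one event of each type. If none of the events occurs, then~\eqref{eq:tail} and the Lipschitz bound for $G$ give
\begin{equation}\label{eq:separated}
 |F(x)-F(y)|\ge7\delta-4\delta-2\delta=\delta\ge\frac{d(x,y)}{2Mb^7}
\end{equation}
for every collapsed pair in the range~\eqref{eq:range}.

We estimate the probability of~\eqref{eq:event}. Put $s'=s/b$ in the near case and $s'=s$ in the far case. Then $s'\le r\le b^3s'$, so some $z\in Z_{s'}$ has $d(x,z)\le s'$. Also $d(y,z)\ge(M-1)r\ge2s'$. Thus $\varphi_{z,s'}(x)=cs'$ and $\varphi_{z,s'}(y)=0$. If $b^3\ge4/c$, it follows that
\[
 \varphi_{z,s'}(u)-\varphi_{z,s'}(v)\ge cs'-2\delta\ge cs'/2.
\]
When all other coefficients are fixed,~\eqref{eq:event} confines $\omega_{z,s'}$ to a ball of radius $14\delta/(cs')$. Put $C_2=14/(ac)$. A near event has probability at most $C_2^3b^{-9}$, and a far event has probability at most $C_2^3b^{-12}$.

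The event for $(u,v)$ depends only on the coefficients of the block whose centers $z$ are within $2s$ of $u$ or $v$. The pair of any neighboring event therefore has an entry within $4s$ of $u$ or $v$. By~\eqref{eq:covering}, there are at most $8\Lambda b^4$ such points in $Y$. The entries of a near pair are within $3Ms$ of each other, and those of a far pair are within $3Mb^3s$. A given point of $Y$ is consequently an entry of at most $6\Lambda Mb^4$ near pairs and $6\Lambda Mb^7$ far pairs. The probabilities of the neighbors of an event have sum at most
\[
 48\Lambda^2MC_2^3\,b^4\bigl(b^4b^{-9}+b^7b^{-12}\bigr)=96\Lambda^2MC_2^3/b.
\]
Since $C_2$ is independent of $b$, we can fix $b$, in terms of the data alone, so that this is at most $1/4$. Lemma~\ref{lem:LLL} provides coefficients for which no event occurs. Doing this for every block proves~\eqref{eq:separated} for all collapsed pairs.

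If $f$ is $m$-regular, choose the coefficients in the disk of radius $a$ in $\{0\}\times\R^2$ instead. Each event now has probability at most $C_2^2b^{-6}$. It is empty unless $|f(u)-f(v)|\le7\delta$, and we discard the empty events. For given $u$, the points $v\in Y$ satisfying this inequality lie in $m$ clusters of diameter at most $14m\delta$, so there are at most $14m^2\Lambda$ of them. Allowing for two orders and two types, the sum over neighbors is at most $8\Lambda b^4\cdot56m^2\Lambda\cdot C_2^2b^{-6}$. This is again at most $1/4$ for large $b$.
\end{proof}

\section{Clusters and regular maps into the line}\label{sec5}

Let $X$ be finite and let $f\colon X\to\R$ be $m$-regular. We fix the constants
\[
 \varepsilon=\frac1{24m^2},\qquad L=61m^2,\qquad H=L+4,\qquad M=4H,\qquad\kappa=\frac1{2M}.
\]

\subsection{Marking the sheet that disappears first}
For $x\in X$ and $r\in\DD$ put
\[
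 \delta_{x,r}(t)=\dist\bigl(t,f(B(x,Hr))\bigr),\qquad t\in\R.
\]
The ball $B(x,Hr)$ meets the inverse image of $[t-s,t+s]$ exactly when $s\ge\delta_{x,r}(t)$. Let $E_r$ consist of the points $x$ for which there is $y\in X$ with $Mr\le d(x,y)<2Mr$ such that the set
\begin{equation}\label{eq:T}
 T=\{t\in[f(x)-r,f(x)+r]:\delta_{y,r}(t)\le\delta_{x,r}(t)\}
\end{equation}
has Lebesgue measure at least $r/2$.

\begin{lemma}\label{lem:detect}
This marking detects collapse with data $(\kappa,M)$.
\end{lemma}
\begin{proof}
A collapsed pair $x,y$ of scale $r$ satisfies $|f(x)-f(y)|<r$. The intervals of radius $r$ about $f(x)$ and $f(y)$ therefore overlap in length at least $r$. One of the inequalities $\delta_{y,r}\le\delta_{x,r}$ and $\delta_{x,r}\le\delta_{y,r}$ holds on at least half of the overlap.
\end{proof}

\subsection{The cluster count}
Call $r\in\DD$ a \emph{splitting scale} of an edge $e=(p,q)$ if $|e|\le\varepsilon r$ and there is $z\in X$ with
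\begin{equation}\label{eq:split}
 |f(z)-f(p)|\le2|e|,\qquad2Hr\le d(p,z)\le10Hr.
\end{equation}

\begin{lemma}\label{lem:clusters}
An edge has at most $3m$ splitting scales.
\end{lemma}
\begin{proof}
Fix $m$ clusters over $[f(p)-2|e|,f(p)+2|e|]$. Their diameters are at most $4m|e|$, which is at most $r$ for every splitting scale $r$. Assign to each splitting scale a cluster containing a point $z$ as in~\eqref{eq:split}. If $r<r'$ receive the same cluster, then $2Hr'\le10Hr+r$, so $r'<8r$. Each cluster is therefore assigned to at most three scales.
\end{proof}

\begin{proposition}\label{prop:regularsparse}
The marking is sparse with data $(\varepsilon,L,6m)$.
\end{proposition}
\begin{proof}
Consider a straight chain of slope $\lambda$ and length $\ell$, and a marked window $J$ of scale $r$ with center $p_i$.

We first bound the slope from below. For $j=0,\dots,m$ choose a vertex with parameter in $[t_i+2jr,t_i+(2j+1)r]\subset J$. This is possible because the edges meeting $J$ are shorter than $r$. By~\eqref{eq:straight}, these $m+1$ vertices are $r/2$-separated, and their values under $f$ lie in an interval of length $3mr(|\lambda|+\varepsilon)$. Two of them belong to the same cluster over this interval. Hence $r/2\le3m^2r(|\lambda|+\varepsilon)$, which gives
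\[
 |\lambda|-\varepsilon\ge\frac1{12m^2}.
\]

The first and last vertices with parameters in $J$ are at parameter distance at least $(L-1)r\ge60m^2r$ from $p_i$. Their values under $f$ thus lie on opposite sides of $f(p_i)$, at distance at least $5r$ from it. For an edge $e=(p,q)$ let $I_e$ be the closed interval with endpoints $f(p)$ and $f(q)$. We have shown that the intervals $I_e$, for the edges whose parameter intervals lie in $J$, cover $[f(p_i)-5r,f(p_i)+5r]$.

Choose $x\in E_r$ with $d(x,p_i)\le4r$, and let $y$ and $T$ be as in~\eqref{eq:T}. The intervals just described cover $T$. Since $I_e$ has length at most $|e|$, the edges in $J$ with $I_e\cap T\ne\emptyset$ have total length at least $r/2$. Let $e=(p,q)$ be one of them, and let $t\in I_e\cap T$. As $d(p,x)\le(L+4)r=Hr$, we have
\[
 \delta_{y,r}(t)\le\delta_{x,r}(t)\le|t-f(p)|\le|e|.
\]
Thus some $z\in B(y,Hr)$ satisfies $|f(z)-f(p)|\le2|e|$. Moreover $d(p,z)$ lies between $(M-2H)r=2Hr$ and $(2M+2H)r=10Hr$. Hence $r$ is a splitting scale of $e$.

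Every marked window of scale $r$ therefore contains edges of total length at least $r/2$ for which $r$ is a splitting scale. In a separated family, an edge lies in at most one window of each scale. By Lemma~\ref{lem:clusters}, the sum of $r/2$ over the family is at most $3m\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:regular} and Corollary~\ref{cor:HS}]
Let $f$ be $m$-regular on an arbitrary metric space. On each finite subset, Lemma~\ref{lem:hyp}(iii), Lemma~\ref{lem:detect} and Proposition~\ref{prop:regularsparse} verify the hypotheses of Theorem~\ref{thm:criterion}, with data depending only on $m$. Lemma~\ref{lem:finite} then gives the theorem. The corollary follows after multiplying the given regular map by a positive constant.
\end{proof}

\section{The packing condition and Ahlfors regularity}\label{sec6}

Here no function $f$ is given. We construct one that oscillates at every location and scale. Disjoint balls away from a chain then take over the role of the clusters.

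\subsection{A function that oscillates at all scales}
\begin{lemma}\label{lem:osc}
On every finite metric space there is a $1$-Lipschitz function $f$ such that
\[
 \diam f\bigl(B(x,400\,d(x,y))\bigr)\ge d(x,y)/1000\qquad(x,y\in X).
\]
\end{lemma}
\begin{proof}
Let $s$ run through the integer powers of $100$ in decreasing order. Let $U_s$ be the set of $x$ for which some $y$ satisfies $s\le d(x,y)<100s$. We construct functions $f_s$ with the following properties:
\begin{enumerate}
\item $|f_s(u)-f_s(v)|\le d(u,v)$ whenever $d(u,v)\le s$;
\item $0\le f_s-f_{100s}\le s/2$;
\item $\diam f_s(B(x,400s))\ge s/4$ for every $x\in U_s$.
\end{enumerate}
For $s>\diam X$ take $f_s=0$. Given $\psi=f_{100s}$, let $Z$ be a maximal $300s$-separated subset of
\[
 S=\{x\in U_s:\diam\psi(B(x,100s))\le s/4\}.
\]
On each of the disjoint balls $B(z,100s)$, $z\in Z$, put
\[
 f_s(u)=\max\{\psi(u),\ \psi(z)+s/2-d(z,u)\},
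\]
and put $f_s=\psi$ elsewhere.

If $f_s(u)\ne\psi(u)$, then $d(z,u)<3s/4$ for some $z\in Z$. Property~(i) for $\psi$ now gives~(ii). If also $d(u,v)\le s$, then both points lie in $B(z,100s)$, where $f_s$ is the maximum of two functions satisfying~(i). This proves~(i).

For $z\in Z$ choose $y$ with $s\le d(z,y)<100s$. Then $f_s(z)=\psi(z)+s/2$ and $f_s(y)=\psi(y)\le\psi(z)+s/4$. This proves~(iii) if $\dist(x,Z)\le300s$. Otherwise $x\notin S$ and $f_s=\psi$ on $B(x,100s)$, so~(iii) holds again.

Since $X$ is finite, $f_s$ equals a fixed function $f_*$ for all small $s$. By~(ii), $0\le f_*-f_s\le s/198$ for every $s$. Choosing $s$ with $s/100<d(u,v)\le s$ in~(i) shows that $f_*$ is $2$-Lipschitz. Choosing $s$ with $s\le d(x,y)<100s$ in~(iii) gives $\diam f_*(B(x,400s))\ge s/5\ge d(x,y)/500$. Take $f=f_*/2$.
\end{proof}

\subsection{Collapse forces a point away from the chain}
Let $X$ be finite and satisfy the packing condition, and take $f$ from Lemma~\ref{lem:osc}. We now use the constants
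\[
 \varepsilon=\kappa=10^{-8},\qquad L=3\cdot10^4,\qquad M=8.
\]
Let $E_r$ consist of all points belonging to a collapsed pair of scale $r$. This marking detects collapse by definition.

\begin{proposition}\label{prop:packingsparse}
The marking is sparse with data $(\varepsilon,L,164\Lambda/\varepsilon)$.
\end{proposition}
\begin{proof}
Consider a straight chain with vertex set $V$, slope $\lambda$ and length $\ell$. We claim that for every marked window $J$, of scale $r$ and center $p$, there is $z_J\in X$ with
\begin{equation}\label{eq:away}
 d(z_J,p)\le10^4r,\qquad\dist(z_J,V)>\varepsilon r.
\end{equation}
Suppose not. Choose a collapsed pair $x,y$ of scale $r$ with $d(x,p)\le4r$, and put $R=d(x,y)\in[8r,16r)$. The ball $B(x,400R)$ lies in $B(p,10^4r)$, so each of its points is within $\varepsilon r$ of $V$. Lemma~\ref{lem:osc} then yields vertices $q,q'$ with
\[
 |f(q)-f(q')|\ge R/1000-2\varepsilon r\ge R/2000,\qquad d(q,q')\le1000R.
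\]
Their parameters differ by at most $2000R$. By~\eqref{eq:straight}, $|\lambda|+\varepsilon\ge2000^{-2}=25\varepsilon$, so $|\lambda|-\varepsilon\ge20\varepsilon$. Now take vertices within $\varepsilon r$ of $x$ and $y$. Their distance, and hence their parameter distance, is at least $R/2$. A second use of~\eqref{eq:straight} gives
\[
 |f(x)-f(y)|\ge10\varepsilon R-2\varepsilon r\ge\kappa R.
\]
This contradicts the choice of $x,y$ and proves the claim.

Given a separated family of marked windows, divide it into $41$ classes according to $\log_2r$ modulo $41$. Let $J,J'$ be distinct windows in one class, with scales $r\ge r'$. If $r=r'$, their centers have parameter distance more than $2Lr$ and so distance at least $Lr$. Hence $d(z_J,z_{J'})\ge r$. If $r>r'$, then $r\ge2^{41}r'$, so $\dist(z_{J'},V)\le10^4r'\le\varepsilon r/2$. In both cases $d(z_J,z_{J'})\ge\varepsilon r/2$ by~\eqref{eq:away}.

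Since $Lr\le\ell$, all the points $z_J$ lie within $2\ell$ of the first vertex of the chain. The packing condition, applied with the radii $\varepsilon r/2$, bounds the sum of the scales in each class by $4\Lambda\ell/\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:packing} and Corollary~\ref{cor:ahlfors}]
On each finite subset, Lemma~\ref{lem:hyp}(ii) and Proposition~\ref{prop:packingsparse} verify the hypotheses of Theorem~\ref{thm:criterion}, with data depending only on $\Lambda$. Lemma~\ref{lem:finite} gives the theorem, and Lemma~\ref{lem:hyp}(i) gives the corollary.
\end{proof}

\section{A linear covering bound does not suffice}\label{sec7}

\subsection{Loops at staggered scales}
A \emph{link} is the graph with vertices $o,p,u,v,q,o'$ and edges $op,pu,pv,uq,vq,qo'$. Its terminals are $o$ and $o'$. A \emph{string} consists of finitely many links joined in series at their terminals.

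\begin{construction}
Let $G_0$ be an edge of length one, with its endpoints as terminals. Suppose that $G_n$ has $V_n$ vertices. Join in series two strings with $k_1=1$ and $k_2=6V_n$ links. Replace each edge of the $i$th string by a copy of $G_n$ scaled by $\tau_i=1/(8k_i)$. The result is $G_{n+1}$, and its terminals are the two outer ends. Let $X_n$ be the vertex set of $G_n$ with the path metric.
\end{construction}

Each $G_n$ has a height function onto $[0,1]$ which is isometric on edges. The path metric is the pullback length metric of this function, and the four-cycle in a link is a loop covering a segment twice. Every point lies on a path between the terminals along which the height increases.

Below, a \emph{copy} means one of the copies of $G_n$ used to build $G_{n+1}$. A \emph{run} is a union of consecutive links in one string, and its \emph{span} is the length of its range of heights. The height function shows that copies are isometrically embedded, that a copy scaled by $\tau$ has diameter $\tau$, and that the diameter of a run is its span. Each string has span $1/2$.

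\subsection{The covering estimate}
Write $P(S,s)$ for the largest number of $s$-separated vertices in $S$.

\begin{lemma}\label{lem:count}
The spaces $X_n$ satisfy~\eqref{eq:covering} with $\Lambda=2532$.
\end{lemma}
\begin{proof}
We first show by induction that
\begin{equation}\label{eq:global}
 P(G_n,s)\le28/s\qquad(0<s\le1).
\end{equation}
This is clear for $n=0$. Assume it for $n$, and let $S\subset G_{n+1}$ be a run of $k$ links with scaling factor $\tau$ and span $T=4k\tau$. Then
\begin{equation}\label{eq:run}
 P(S,s)\le42T/s\quad(s\le\tau),\qquad P(S,s)\le1+12T/s\quad(s>\tau).
\end{equation}
For $s\le\tau$, apply~\eqref{eq:global} to the $6k$ copies. For $\tau<s\le8\tau$, each copy contains at most one point of an $s$-separated set. For $s>8\tau$, let $j$ be the largest integer with $4j\tau<s$. Then $j\ge s/(8\tau)$, and $S$ is a union of $\lceil k/j\rceil$ runs of diameter less than $s$. This proves~\eqref{eq:run}.

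For $s\le1$, each of the two strings therefore contributes at most $21/s$. If $s>\tau_2$, the second contributes at most $7/s$. If $s\le\tau_2$, the first has at most $6V_n\le1/s$ vertices altogether. This proves~\eqref{eq:global} for $n+1$.

Next, if $o$ is a terminal of $G_n$, then
\begin{equation}\label{eq:terminal}
 P(B(o,R),s)\le211R/s\qquad(0<s\le R).
\end{equation}
This is clear for $n=0$, and for $R\ge1/2$ it follows from~\eqref{eq:global} and $\diam G_n=1$. Otherwise the ball lies in one string, with scaling factor $\tau$. If $R<\tau$, it lies in the single copy adjacent to $o$, and we use induction. If $R\ge\tau$, it lies in a run of span at most $5R$, and we use~\eqref{eq:run}.

Finally consider any ball $B(x,R)$ in $G_{n+1}$, and choose a copy containing $x$. If the ball contains neither terminal of this copy, it lies in the copy, and the lemma follows by induction. Otherwise its intersection with either string, if nonempty, contains a terminal $v$ of a copy in that string, and so lies in $B(v,2R)$. Let $\tau$ be the scaling factor of the string. If $2R<\tau$, the intersection lies in the at most three copies adjacent to $v$, and~\eqref{eq:terminal} gives the bound $1266R/s$. If $2R\ge\tau$, it lies in a run of span at most $20R$, and~\eqref{eq:run} gives $841R/s$. Adding the bounds for the two strings finishes the proof.
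\end{proof}

\subsection{Proof of Theorem~\ref{thm:example}}
\begin{proof}
By Lemma~\ref{lem:count}, only the distortion estimate remains. Let $F$ map $X_n$ into a Hilbert space without decreasing distances, and call $|F(x)-F(y)|/d(x,y)$ the \emph{stretch} of a pair. Suppose that $n\ge1$ and that the terminals of $G_n$ have stretch $S\ge1$. By the triangle inequality, the terminals of some link have stretch at least $S$. Let $\tau$ be its scaling factor, and let $S'$ be the largest stretch of the terminal pairs of its six copies. Since $d(u,v)=2\tau$, the quadrilateral inequality in Hilbert space gives
\[
 |F(p)-F(q)|^2+4\tau^2\le4S'^2\tau^2.
\]
Hence $4S\le2S'+2\sqrt{S'^2-1}$, which implies $S'^2\ge S^2+1/2$. Repeating the argument inside the copy that realizes $S'$, we find after $n$ steps a pair with stretch at least $\sqrt{1+n/2}$.
\end{proof}

\section{Open questions}\label{sec8}

\subsection{Dependence of the distortion on the data}
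All the constants in Sections~\ref{sec3}--\ref{sec6} depend polynomially on $m$ or on $\Lambda$, and we have not tried to optimize the exponents. Part of the loss comes from insisting on a three-dimensional target.

\begin{question}
How fast does the largest Hilbert space distortion of a space with an $m$-regular map into $\R$ grow with $m$? Is it bounded by a power of $\log m$ for large $m$?
\end{question}

\subsection{Embeddings into the plane}
The obstruction to a two-dimensional target given in Section~\ref{sec1} is topological. The random choice in Section~\ref{sec4} does not use any planarity that the space may have.

\begin{question}
Which Ahlfors $1$-regular metric spaces admit a bi-Lipschitz embedding into $\R^2$?
\end{question}

\begin{thebibliography}{99}

\bibitem{AGPP}
R. J. Aliaga, C. Gartland, C. Petitjean, and A. Proch\'azka,
Purely $1$-unrectifiable metric spaces and locally flat Lipschitz functions,
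\emph{Trans. Amer. Math. Soc.} \textbf{375} (2022), 3529--3567.

\bibitem{AS}
N. Alon and J. H. Spencer,
\emph{The Probabilistic Method}, fourth ed.,
Wiley, Hoboken, NJ, 2016.

\bibitem{As}
P. Assouad,
Plongements lipschitziens dans $\R^n$,
\emph{Bull. Soc. Math. France} \textbf{111} (1983), 429--448.

\bibitem{Ba}
D. Bate,
Purely unrectifiable metric spaces and perturbations of Lipschitz functions,
\emph{Acta Math.} \textbf{224} (2020), 1--65.

\bibitem{CK}
J. Cheeger and B. Kleiner,
Differentiability of Lipschitz maps from metric measure spaces to Banach spaces with the Radon--Nikod\'ym property,
\emph{Geom. Funct. Anal.} \textbf{19} (2009), 1017--1028.

\bibitem{DS}
G. David and S. Semmes,
\emph{Fractured Fractals and Broken Dreams},
Oxford University Press, New York, 1997.

\bibitem{DE}
G. C. David and S. Eriksson-Bique,
Regular mappings and non-existence of bi-Lipschitz embeddings for slit carpets,
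\emph{Adv. Math.} \textbf{364} (2020), 107047.

\bibitem{DEV}
G. C. David, S. Eriksson-Bique, and V. Vellis,
Bi-Lipschitz embeddings of quasiconformal trees,
\emph{Proc. Amer. Math. Soc.} \textbf{151} (2023), 2031--2044.

\bibitem{DPT}
G. C. David, P. Pankka, and J. T. Tyson,
The Heinonen--Semmes problems after thirty years,
\emph{Conform. Geom. Dyn.} \textbf{30} (2026), 86--134; arXiv:2510.19179.

\bibitem{EJ}
S. Eriksson-Bique and N. Joutsenlahti,
Quantitative non-embeddability theorems and metric embeddings of slit carpets,
\emph{arXiv:2605.27026} (2026).

\bibitem{GW}
C.-Y. Guo and M. Williams,
The canonical induced metric for topological branched coverings and geometric applications,
\emph{arXiv:1509.02638}, revised version.

\bibitem{GKL}
A. Gupta, R. Krauthgamer, and J. R. Lee,
Bounded geometries, fractals, and low-distortion embeddings,
in \emph{Proc. 44th IEEE Symposium on Foundations of Computer Science}, 2003, 534--543.

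\bibitem{HS}
J. Heinonen and S. Semmes,
Thirty-three yes or no questions about mappings, measures, and metrics,
\emph{Conform. Geom. Dyn.} \textbf{1} (1997), 1--12.

\bibitem{J1}
P. W. Jones,
$L^\infty$ estimates for the $\overline\partial$ problem in a half-plane,
\emph{Acta Math.} \textbf{150} (1983), 137--152.

\bibitem{J2}
P. W. Jones,
Rectifiable sets and the traveling salesman problem,
\emph{Invent. Math.} \textbf{102} (1990), 1--15.

\bibitem{La1}
T. J. Laakso,
Ahlfors $Q$-regular spaces with arbitrary $Q>1$ admitting weak Poincar\'e inequality,
\emph{Geom. Funct. Anal.} \textbf{10} (2000), 111--123.

\bibitem{La2}
T. J. Laakso,
Plane with $A_\infty$-weighted metric not bilipschitz embeddable to $\R^n$,
\emph{Bull. London Math. Soc.} \textbf{34} (2002), 667--676.

\bibitem{LP}
U. Lang and C. Plaut,
Bilipschitz embeddings of metric spaces into space forms,
\emph{Geom. Dedicata} \textbf{87} (2001), 285--307.

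\bibitem{NN}
A. Naor and O. Neiman,
Assouad's theorem with dimension independent of the snowflaking,
\emph{Rev. Mat. Iberoam.} \textbf{28} (2012), 1123--1142.

\bibitem{Sc}
R. Schul,
Ahlfors-regular curves in metric spaces,
\emph{Ann. Acad. Sci. Fenn. Math.} \textbf{32} (2007), 437--460.

\bibitem{Zh}
D. Zhong,
Pullback metrics and homological obstructions to BLD remetrization of branched covers,
\emph{arXiv:2610.01087} (2026).

\end{thebibliography}
\end{document}
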